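\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\USp}{USp}

\begin{document}

\title{The Sato--Tate law for Fourier coefficients of Stark units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperbolic matrix of trace $N+2$ determines an abelian group of order $N$ and a function on it whose values are built from Stark units of a real quadratic field. Above the second real place, its values away from the origin lie on the unit circle. We prove that its normalized Fourier coefficients follow the semicircle law as $N\to\infty$, uniformly in the field. More generally, the Fourier coefficients of its $k$-th power are distributed like traces in $\USp(2k)$, and different powers and translates are independent, with a power saving. The proof uses an integral of Faddeev's quantum dilogarithm, and the Galois group of a $q$-difference equation with $|q|=1$ plays the role of the monodromy group.
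\end{abstract}
\maketitle

\section{Introduction}

Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$ satisfy $c>0$ and $N=a+d-2>0$. Let $\tau$ be the fixed point of $\gamma$ for which $\varepsilon=c\tau+d>1$. Then $\varepsilon$ is a unit of the real quadratic field $\K=\Q(\tau)$, it satisfies $\varepsilon+\varepsilon^{-1}=N+2$, and it preserves $L=\Z+\Z\tau$. The group
\begin{align*}
G=(\varepsilon-1)^{-1}L/L
\end{align*}
has order $N$. Put $\e(z)=e^{2\pi iz}$. If $x=x_1\tau+x_2$ with $x_1,x_2\in\Q$ represents a non-zero element of $G$, we set
\begin{align}
S(x)=\lim_{\substack{w\to\tau\\ \operatorname{Im}w>0}}
\left|\frac{\varpi_x(w)}{\varpi_x(\gamma w)}\right|^2,\qquad
\varpi_x(w)=\prod_{j\ge0}\bigl(1-\e((x_1+j)w+x_2)\bigr).
\label{eq:def-S}
\end{align}
We also set $S(0)=\varepsilon$. For example, if $\gamma=\left(\begin{smallmatrix}N+2&-1\\1&0\end{smallmatrix}\right)$, then $G\cong\Z/N\Z$, and $S(j)$ is the square of the double sine function with periods $1,\varepsilon$ at the point $1+j(\varepsilon-1)/N$, where $0\le j<N$.

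By work of Shintani and Kopp \cite{Sh,Kopp}, the numbers $S(x)$ are products of rational powers of Stark units. Radchenko and Wheeler recently proved that they are algebraic \cite{RW1} and that they obey Stark's reciprocity law \cite{RW2}. Fix an automorphism $\sigma$ of $\C$ which is non-trivial on $\K$, and put $u(x)=\sigma(S(x))$. The reciprocity law gives $|u(x)|=1$ for $x\ne0$, but it does not locate these numbers on the circle. We study the real numbers
\begin{align*}
\Kl_k(\chi)=\frac{1}{\sqrt N}\sum_{x\in G}u(x)^k\chi(x)\qquad(k\ge1),
\end{align*}
where $\chi$ is a character of $G$.

Their model is the Kloosterman sum $p^{-1/2}\sum_{x\ne0}\e((x^{-1}+yx)/p)$, which is also a Fourier coefficient of a function of absolute value one. Katz \cite{K1} proved that, as $y$ varies and $p\to\infty$, these sums follow the Sato--Tate law, and that Kloosterman sums of rank $2k$ are distributed like traces in $\USp(2k)$. His proof combines Deligne's equidistribution theorem \cite{D2} with the computation of a monodromy group.

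For Stark units the earlier results are algebraic. In \cite{RW1} the Fourier transforms of the finite quantum dilogarithm, whose absolute value is $\sqrt S$, and of a ratio of two of its translates are evaluated in closed form. Garoufalidis, Radchenko and Wheeler \cite{GRW} express traces of quantum modular cocycles as sums over $G$ and study their arithmetic nature. To our knowledge no distribution law for such sums has been proved.

We prove the analogue of Katz's theorem. For $-2\le t_1<t_2\le2$, we have
\begin{align*}
\frac1N\,\#\{\chi\mid t_1\le\Kl_1(\chi)\le t_2\}\longrightarrow
\frac1{2\pi}\int_{t_1}^{t_2}\sqrt{4-t^2}\,dt
\end{align*}
along every sequence of pairs $(\gamma,\sigma)$ with $N\to\infty$. The field $\K$ is allowed to vary. For general $k$, the number $\Kl_k(\chi)$ is the trace of a conjugacy class $\theta_k(\chi)$ of $\USp(2k)$. If the pairs $(k_1,\chi_1),\ldots,(k_\nu,\chi_\nu)$ are distinct, then
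\begin{align*}
\bigl(\theta_{k_1}(\chi\chi_1),\ldots,\theta_{k_\nu}(\chi\chi_\nu)\bigr)
\end{align*}
becomes equidistributed for the Haar measure of $\prod_j\USp(2k_j)$ as $\chi$ varies. Each Weyl sum is $O(N^{-\eta})$ for some $\eta>0$, uniformly in $\gamma$, $\sigma$ and the $\chi_j$ (Theorem \ref{thm:main}). The exponent we obtain is explicit, but smaller than the exponent $1/2$ known over finite fields. As a consequence, partial sums of Stark units have the limit law which Kowalski and Sawin \cite{KS} found for Kloosterman paths.

In the proof, an integral of the quantum dilogarithm takes the place of the Frobenius map, and a $q$-difference Galois group takes the place of the monodromy group. The classes $\theta_k(\chi)$ are obtained by the tensor power argument of Rankin and Deligne \cite{D1}. No analogue of \cite{D2} is needed. Instead we observe that the coefficients of certain $L$-polynomials are positive definite functions on $G$. The only arithmetic input is the equality $|u(x)|=1$, which rests on the recent preprint \cite{RW2}.

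Section \ref{sec:prelim} collects known facts. In Section \ref{sec:system} we introduce the $q$-difference system and compute its Galois group, and in Section \ref{sec:integral} we relate it to Stark units. The equidistribution theorem is proved in Section \ref{sec:ST}. Two analytic propositions are deferred to Appendices \ref{app:A} and \ref{app:B}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The modular quantum dilogarithm}

Put $q=\e(\tau)$. It has absolute value one and is not a root of unity. Consider the group
\begin{align*}
Z=\{(s,t)\in\C^2\mid s-\varepsilon t\in L\}/\Z^2
\end{align*}
and its characters $X=\e(s)$ and $Y=\e(t)$. Write $s-\varepsilon t=l_1+l_2\varepsilon$ with $l_1,l_2\in\Q$, and set $\xi=s-l_1$ and $m=cl_2$. Then $(\xi,m)$ identifies $Z$ with $\C\times\Z/c\Z$, and
\begin{align*}
X=\e(\xi-dm/c),\qquad Y=\e(\xi/\varepsilon-m/c).
\end{align*}
The elements $\alpha=(\tau,0)$ and $\beta=(0,\tau)$ of $Z$ have coordinates $(\xi,m)=(\varepsilon/c,1)$ and $(-1/c,-a)$. We put $\delta=\alpha+\beta$. The symmetric bicharacter
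\begin{align*}
B(p,p')=\e(c\xi\xi'/\varepsilon-dmm'/c)
\end{align*}
satisfies $B(p,\alpha)=X(p)$ and $B(p,\beta)=Y(p)^{-1}$.

The subgroup $\Delta=\{X=Y\}$ consists of the points $(s,t)=(x,x)$ with $(\varepsilon-1)x\in L$. Thus $G=\Delta/\Z\delta$. The group $\R\times\Z/c\Z$ is self-dual under $B$, and $\Delta$ is the annihilator of $\Z\delta$ in it. Hence $B$ induces a perfect pairing $B(x,y)$ on $G$.

Let $\Phi_{\gamma,j,l}(z;w)$ be Faddeev's modular quantum dilogarithm, that is, the meromorphic continuation of
\begin{align*}
\frac{(\e(z+jw);\e(w))_\infty}{(\e(z/(cw+d)+l\gamma w);\e(\gamma w))_\infty}.
\end{align*}
By its quasi-periodicity, $\Phi(z+j\tau,z/\varepsilon+l\tau)=\Phi_{\gamma,j,l}(z;\tau)$ is a well-defined meromorphic function on $Z$. It has the following properties (see \cite[Section 2]{RW1} and \cite[Appendix A]{AK}).
\begin{enumerate}
\item $\Phi(p+\alpha)=(1-X)^{-1}\Phi(p)$ and $\Phi(p+\beta)=(1-Y)\Phi(p)$.
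\item Its zeros are the points $j\alpha+l\beta$ with $j\le0<l$, and its poles are those with $l\le0<j$. They are all simple.
\item $\Phi\to1$ as $\xi\to\infty$ in a closed sector of the upper half-plane. On each component of $Z$, the product $\Phi(p+\delta)\Phi(-p)\exp(\pi ic\xi^2/\varepsilon)$ is the exponential of an affine function of $\xi$.
\item For $0\ne x\in G$, the limit of $\varpi_x(w)/\varpi_x(\gamma w)$ at $\tau$ is $\Phi(x,x)$, and $\overline{\Phi(x,x)}=\Phi(-x,-x)^{-1}$.
\end{enumerate}

We set
\begin{align*}
H(p)=\frac{\Phi(p+\delta)}{\Phi(-p)},\qquad R(X)=(1-X)(1-X^{-1}).
\end{align*}

\begin{lem}\label{lem:H}
The function $H$ satisfies
\begin{align}
H(p-\alpha)=R(X)H(p),\qquad H(p+\beta)=R(qY)H(p).
\label{eq:H-shift}
\end{align}
Its poles are $-\beta$, where $\xi=1/c$, and points where $\xi$ is real and at least $2/c$. It decays like a Gaussian in the sectors $\pi/8\le|\arg\xi|\le3\pi/8$. If $p\in\Delta$ represents $x\in G$ and $\xi(p)<0$, then $H(p)=S(x)$.
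\end{lem}

\begin{proof}
The first three assertions follow from (1), (2) and (3). For $x\ne0$ the last one follows from (1) and (4). Next, $H(0)=\lim_{p\to0}(1-Y)/(1-X)=\varepsilon^{-1}$. Since $H(p-\delta)=H(p)R(X)/R(Y)$, we get $H(j\delta)=\varepsilon$ for all $j\le-1$.
\end{proof}

\subsection{Stark units}

Let $\infty_2$ be the real place of $\K$ defined by $\sigma$. For a ray class $\mathfrak c$ modulo $\mathfrak f\infty_2$, Stark's number \cite{St} is
\begin{align*}
\epsilon_{\mathfrak c}=\exp\bigl(\zeta'(0,\mathfrak c)-\zeta'(0,\mathfrak{rc})\bigr),
\end{align*}
where $\mathfrak r$ is the class of an element congruent to $1$ modulo $\mathfrak f$ and negative at $\infty_2$. We use the following part of Stark's conjecture.

\begin{thm}[\cite{RW1,RW2}]\label{thm:stark}
A positive power of $\epsilon_{\mathfrak c}$ lies in the ray class field modulo $\mathfrak f\infty_2$, and the Artin symbol of $\mathfrak r$ sends it to its inverse.
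\end{thm}

\begin{prop}\label{prop:circle}
For every $\gamma$ and every $x\in G$, we have $\overline{u(x)}=u(-x)$. If $x\ne0$, then $|u(x)|=1$.
\end{prop}

\begin{proof}
We have $u(0)=\varepsilon^{-1}$, and $S(-x)=S(x)^{-1}$ for $x\ne0$. So it suffices to prove the second assertion. The Artin symbol of $\mathfrak r$ is complex conjugation at every place above $\infty_2$, so $|\sigma(\epsilon_{\mathfrak c})|=1$. If $L$ is a fractional ideal of the maximal order, then $S(x)$ is a rational power of some $\epsilon_{\mathfrak c}$ by \cite[Theorem 1.1]{Kopp} (see also \cite[Section 2.3]{RW1}), and we are done.

In general, $L$ contains such an ideal, with a basis $f_1,\ f_2\tau+f_3$, where the $f_j$ are integers and $f_1,f_2>0$. Put $w_0=(f_2w+f_3)/f_1$. Then
\begin{align*}
(\e(z);\e(w))_\infty=\prod_{0\le j<f_1}\ \prod_{0\le l<f_2}
\bigl(\e((z+j+lw)/f_1);\e(w_0)\bigr)_\infty .
\end{align*}
Replacing $\gamma$ by $\gamma^n$ raises \eqref{eq:def-S} to the $n$-th power. For suitable $n$, the matrix $\gamma^n$ acts on $w_0$ by an integral matrix and fixes every $x+j+l\tau$ modulo the ideal. Hence $S(x)^n$ is a product of values of the kind already treated.
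\end{proof}

\subsection{$q$-difference systems}

By the system $A\in\mathrm{GL}_\ell(\C(U))$ we mean the equation $f(qU)=A(U)f(U)$. We recall some algebraic facts, which only require that $q$ is not a root of unity \cite{PS,DV}.

A system has a Galois group in $\mathrm{GL}_\ell(\C)$. Subsystems and rational solutions of its tensor constructions correspond to invariant subspaces and invariant vectors. The Galois groups over $\C((U))$ and $\C((U^{-1}))$ are subgroups of it. Over either of these fields, a system of rank one is equivalent to some $\lambda U^j$, and it determines $j\in\Z$ and $\lambda\in\C^\times/q^{\Z}$. After roots of $U$ are adjoined, every composition factor of a system has the form $\lambda U^\kappa$ with $\kappa\in\Q$. These factors are read from the Newton polygon, and the $\kappa$ are the slopes. Over $\C((U^{\pm1}))$ itself, a system is the direct sum of parts with a single slope, compatibly with tensor products.

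\begin{definition}
A system is \emph{admissible} if $A\in\mathrm{GL}_\ell(\C[U,U^{-1}])$ and all its composition factors $\lambda U^\kappa$ at $0$ and at $\infty$ satisfy $\lambda\in\e(\K)$.
\end{definition}

\begin{prop}\label{prop:finite}
Let $A$ be admissible, and suppose that only the powers $U^j$ with $|j|\le D$ occur in it. Let $\cD f=f(qU)-A(U)f(U)$ act on the space $\cO(\C^\times)^\ell$ of holomorphic vectors. Then $\ker\cD$ consists of Laurent polynomials, and $\dim\operatorname{coker}\cD\le\ell(2D+1)$.
\end{prop}

The proof is given in Appendix \ref{app:A}.

\section{The Kloosterman system}\label{sec:system}

\subsection{Definition}

Fix $k\ge1$ and write $R(T)^k=\sum_jr_jT^j$. Then $r_j=r_{-j}$ and $r_k=(-1)^k$. For $U\in\C$, let $V_U$ be the space of sequences $(v_l)_{l\in\Z}$ such that
\begin{align}
\sum_jr_jv_{l+j}=q^lUv_l\qquad(l\in\Z).
\label{eq:rec}
\end{align}
We identify it with $\C^{2k}$ by the coordinates $v_{-k},\ldots,v_{k-1}$. The shift $(v_l)\mapsto(v_{l+1})$ maps $V_U$ to $V_{qU}$. We denote its matrix by $A_k(U)$. It is a polynomial of degree one in $U$.

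The alternating form
\begin{align*}
W(v,v')=\sum_{j<0\le l}r_{l-j}(v_jv'_l-v_lv'_j)
\end{align*}
has an integral Gram matrix of determinant one. The shift changes its value by $v_0\sum_jr_jv'_j-v'_0\sum_jr_jv_j$, which is zero by \eqref{eq:rec}. Hence $A_k(U)$ lies in the symplectic group $\Sp_{2k}$ of $W$.

\subsection{The Galois group}

\begin{thm}\label{thm:galois}
Suppose that the pairs $(k_j,h_j)\in\Z_{\ge1}\times\K/L$ $(1\le j\le\nu)$ are distinct. Set
\begin{align*}
\bG=\prod_j\Sp_{2k_j},\qquad \bA(U)=\bigl(A_{k_j}(\e(h_j)U)\bigr)_j .
\end{align*}
Then the Galois group of $\bA$ is $\bG$. For every algebraic representation $\rho$ of $\bG$, the system $\rho(\bA)$ is admissible.
\end{thm}

\begin{proof}
We first consider one system $A=A_k(\e(h)U)$, with Galois group $\mathcal G\subset\Sp_{2k}$.

The matrix $A(0)$ is a single unipotent Jordan block, because $R(T)=-(T-1)^2/T$. Over $\C((U))$ the system is equivalent to the constant system $A(0)$, whose Galois group is the one-parameter group through $A(0)$. So the identity component $\mathcal G^0$ contains a unipotent element with one Jordan block.

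At $\infty$, the Newton polygon of \eqref{eq:rec} gives the slopes $\pm1/k$, each with multiplicity $k$. The composition factors $\lambda U^{\pm1/k}$ satisfy $\lambda^k\in\e(\K)$, and hence $\lambda\in\e(\K)$. This proves admissibility, since the condition on composition factors passes to tensor products and direct summands. The slope decomposition also gives a cocharacter of $\mathcal G^0$ with exactly two weights.

Next we show that $A$ is irreducible. Any subsystem of an admissible system meets $\C[U,U^{-1}]^\ell$ in a free module on which the shift is bijective. Its determinant is therefore equivalent over $\C(U)$ to some $\lambda U^j$. For a subsystem of $A$, the structure at $0$ gives $j=0$. Let $\ell_\pm\le k$ be the ranks of its two parts at $\infty$. Their determinants have the slopes $\pm\ell_\pm/k$, which are integers with sum $j=0$. So its rank is $0$ or $2k$.

It follows that $\mathcal G^0$ acts semisimply. Because of the single Jordan block, it acts irreducibly and its Lie algebra is simple. By \cite[Theorem 11.6]{K1}, a simple irreducible subalgebra of $\mathfrak{sp}_{2k}$ containing a nilpotent element with one Jordan block is either $\mathfrak{sp}_{2k}$ or $\mathfrak{sl}_2$ acting on $\mathrm{Sym}^{2k-1}\C^2$. In the second case every non-trivial cocharacter has $2k$ distinct weights, so $k=1$. Thus $\mathcal G=\Sp_{2k}$.

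By the Goursat--Kolchin--Ribet criterion \cite[Section 1.8]{K2}, the Galois group of $\bA$ is the full product unless two of its components become equivalent after a twist by a system of rank one. Such components have the same $k$. The twisting system is a subsystem of an admissible system, so it is equivalent to some $\lambda U^j$. It is trivial at $0$, and hence trivial. Finally, the part of slope $1/k$ of $A_k(\e(h)U)$ has determinant $\lambda_0\e(h)U$, with $\lambda_0$ independent of $h$. It determines $\e(h)$ modulo $q^{\Z}$, that is, $h$ modulo $L$. So distinct components are inequivalent.
\end{proof}

Combining Theorem \ref{thm:galois} with Proposition \ref{prop:finite}, we obtain the following.

\begin{cor}\label{cor:inv}
The holomorphic solutions of $\rho(\bA)$ on $\C^\times$ are exactly the constant $\bG$-invariant vectors.
\end{cor}

\section{Fourier coefficients as traces}\label{sec:integral}

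\subsection{An integral solution}

Take $\xi_0<0$. Let $C\subset Z$ be the contour which, in each of the $c$ components, runs upwards along the two rays $\xi_0+e^{\pm\pi i/4}\R_{\ge0}$. We choose $\xi_0$ so that $C+\beta$ avoids $\Delta$. For $w\in Z$, put $U=X(w)$, $V=Y(w)$ and
\begin{align*}
\phi(w)=\varepsilon^{-1/2}V^{-1}\int_CH(p)^kB(p,w)\,d\xi .
\end{align*}
By Lemma \ref{lem:H}, the function $\phi$ is entire, and $C$ can be moved to the left without changing it. Writing $\phi_{jl}=\phi(w+j\alpha+l\beta)$, we have
\begin{align}
\phi_{jl}=\varepsilon^{-1/2}V^{-1}\int_CH(p)^kB(p,w)X^j(qY)^{-l}\,d\xi .
\label{eq:phi-jl}
\end{align}
Translate $C$ by $-\alpha$ or by $\beta$ and use \eqref{eq:H-shift}. This gives
\begin{align*}
\sum_jr_j\phi(w+j\alpha)=U\phi(w),\qquad \sum_lr_l\phi(w+l\beta)=V\phi(w).
\end{align*}
So $(\phi_{jl})$ solves \eqref{eq:rec} in $j$ with parameter $U$, and in $l$ with parameter $V$. We define a linear map $\Psi(w)$ from the latter solution space to the former by
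\begin{align*}
(\Psi(w)v)_j=W\bigl(v,(\phi_{jl})_l\bigr).
\end{align*}
Since the shift preserves $W$, it satisfies
\begin{align}
\Psi(w+\alpha)=A_k(U)\Psi(w),\qquad \Psi(w+\beta)A_k(V)=\Psi(w).
\label{eq:Psi-shift}
\end{align}

\subsection{Trace and determinant}

In the next proof we write an integrand as the difference of two translates of one function, so that only residues remain. This device is used for integrals of the hyperbolic gamma function in \cite{GK,T}, and at real quadratic points in \cite{RW1}. Trace identities of the same type appear in \cite{GRW}.

\begin{prop}\label{prop:trace}
For $y\in G$, we have
\begin{align*}
\tr\Psi(y,y)=\frac1{\sqrt N}\sum_{x\in G}S(x)^kB(x,y).
\end{align*}
\end{prop}

\begin{proof}
Let $w=(y,y)$, so that $U=V$. By definition, the trace equals $\sum_{j<0\le l}r_{l-j}(\phi_{jl}-\phi_{lj})$. Summing a geometric series for each value of $l-j$, we find
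\begin{align*}
\sum_{j<0\le l}r_{l-j}\bigl(X^j(qY)^{-l}-X^l(qY)^{-j}\bigr)
=\frac{R(qY)^k-R(X)^k}{X/(qY)-1}.
\end{align*}
Set $g(p)=H(p)^kB(p,w)/(X/Y-1)$. From \eqref{eq:H-shift}, \eqref{eq:phi-jl} and $U=V$, we obtain
\begin{align*}
\varepsilon^{1/2}\tr\Psi(w)=\int_C\bigl(g(p+\beta)-g(p-\alpha)\bigr)d\xi
=\Bigl(\int_{C+\beta}-\int_{C-\alpha}\Bigr)g\,d\xi .
\end{align*}
The region between the two contours is a fundamental domain for $\Z\delta$, and its real points have $\xi<0$. So the poles of $g$ in it are the points of $\Delta$, one for each $x\in G$. By Lemma \ref{lem:H}, the residue is
\begin{align*}
\frac{S(x)^kB(x,y)}{2\pi i(1-\varepsilon^{-1})}.
\end{align*}
The formula follows because $\varepsilon^{1/2}-\varepsilon^{-1/2}=\sqrt N$.
\end{proof}

\begin{prop}\label{prop:det}
The determinant of $\Psi$ is constant and equal to $\pm1$.
\end{prop}

\begin{proof}
By \eqref{eq:Psi-shift}, the entire function $\det\Psi(\varepsilon z,z)$ has the dense group of periods $L$. Hence $\det\Psi$ is constant. Up to sign it equals $\det(\phi_{jl})_{-k\le j,l<k}$, which we compute in a limit.

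Move the vertices of $C$ to $3/(2c)$. The only pole crossed is $p=-\beta$, and $H(p-\beta)=H(p)/R(Y)$. Let $\xi'=\xi(w)$ tend to $i\infty$ with bounded real part. Then
\begin{align*}
\phi(w)=Q(c\xi')+O(e^{-\pi\operatorname{Im}\xi'/\varepsilon}),\qquad
Q(z)=-\frac{2\pi i}{\varepsilon^{1/2}}\operatorname*{Res}_{p=0}
\frac{H(p)^k\,\e(\xi z/\varepsilon)}{(2\sin(\pi\xi/\varepsilon))^{2k}}\,d\xi .
\end{align*}
Since $H(0)=\varepsilon^{-1}$, the polynomial $Q$ has leading term $\pm\varepsilon^{1/2-k}z^{2k-1}/(2k-1)!$.

It remains to evaluate $\det\bigl(Q(z+j\varepsilon-l)\bigr)$. Take successive differences of rows and of columns. The matrix becomes anti-triangular, with the anti-diagonal entries $\pm\varepsilon^{j+1/2-k}$ for $0\le j<2k$. Their product is $\pm1$.
\end{proof}

\subsection{Frobenius elements}

Let $\Gamma$ be the group of affine maps $z\mapsto\varepsilon^nz+\lambda$ with $n\in\Z$ and $\lambda\in L$. It is generated by $L$ and $\varphi(z)=\varepsilon z$. By a \emph{cocycle extending the system $A$} we mean a family of holomorphic maps $\Pi_g:\C\to\mathrm{GL}_\ell(\C)$ $(g\in\Gamma)$ such that
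\begin{align*}
\Pi_{gg'}(z)=\Pi_g(g'z)\Pi_{g'}(z),
\end{align*}
and such that the translations by $1$ and by $\tau$ give the identity and $A(\e(z))$, respectively.

For $n\ge1$, we denote by $N_n,G_n,S_n,B_n,\Psi_n$ the objects attached to $\gamma^n$. Note that $\tau$, $L$ and $A_k$ do not depend on $n$, and that $G\subset G_n$. For $y\in G_n$, the map $g(z)=\varepsilon^n(z-y)+y$ belongs to $\Gamma$, and we set
\begin{align*}
F_n(y)=\Pi_g(y).
\end{align*}
Its conjugacy class depends only on $y$ modulo $L$, and $F_{nj}(y)=F_n(y)^j$.

\begin{prop}\label{prop:cocycle}
There is a cocycle with values in $\Sp_{2k}(\C)$ extending $A_k$ whose elements $F_n(y)=F_{k,n}(y)$ satisfy
\begin{align}
\zeta_n\tr F_{k,n}(y)=\frac1{\sqrt{N_n}}\sum_{x\in G_n}S_n(x)^kB_n(x,y)\qquad(y\in G_n).
\label{eq:frob}
\end{align}
Here $\zeta_n$ is independent of $y$, and $\zeta_n^{4k}=1$.
\end{prop}

\begin{proof}
The system $A_k$ determines $\Pi_\lambda$ for $\lambda\in L$. By \eqref{eq:Psi-shift},
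\begin{align}
\Psi_n(s+\lambda,t+\lambda')\,\Pi_{\lambda'}(t)=\Pi_\lambda(s)\,\Psi_n(s,t)
\qquad(\lambda,\lambda'\in L).
\label{eq:equiv}
\end{align}
Hence the pull-back of $W$ by $\Psi(\varepsilon z,z)$ is an $L$-invariant bilinear form. By Corollary \ref{cor:inv} it equals $\omega W$ for a constant $\omega$, and $\omega^k=\det\Psi=\pm1$. Put $\Pi_\varphi(z)=\omega^{-1/2}\Psi(\varepsilon z,z)$. By \eqref{eq:equiv} this respects the relations of the semidirect product $\Gamma$, so it defines a symplectic cocycle.

Similarly, $\Pi_{\varphi^n}(z)^{-1}\Psi_n(\varepsilon^nz,z)$ is an $L$-invariant endomorphism. So it is a constant scalar $\zeta_n$, and $\zeta_n^{2k}=\pm1$ by Proposition \ref{prop:det}. By \eqref{eq:equiv}, we have $\Psi_n(gz,z)=\zeta_n\Pi_g(z)$ for every $g$ with linear part $\varepsilon^n$. Now apply Proposition \ref{prop:trace} to $\gamma^n$.
\end{proof}

For $h\in G$, translation by $h$ normalizes $\Gamma$. Transporting the cocycle by it, we get a cocycle extending $A_k(\e(h)U)$, with the elements $F_{k,n}(y+h)$.

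\section{The Sato--Tate law}\label{sec:ST}

\subsection{A trace formula}

A cocycle defines an action of $\Gamma$ on $\mathcal V=\cO(\C)^\ell$ by $(gf)(gz)=\Pi_g(z)f(z)$. So $\varphi$ acts on the homology groups $\mathcal H_j=H_j(L,\mathcal V)$. The operator $f\mapsto f(z+1)-f(z)$ is surjective on entire functions, and its kernel is $\cO(\C^\times)$. Therefore
\begin{align*}
\mathcal H_0=0,\qquad \mathcal H_1\cong\operatorname{coker}\cD,\qquad
\mathcal H_2=\mathcal V^L=\ker\cD .
\end{align*}
The action of $\varphi$ on $\mathcal H_2$ is its action on $\mathcal V^L$, since $\det\gamma=1$.

\begin{prop}\label{prop:lefschetz}
For a cocycle extending an admissible system, and for $n\ge1$, we have
\begin{align*}
\sum_{y\in G_n}\tr F_n(y)=(1-\varepsilon^{-n})
\bigl(\tr(\varphi^n|\mathcal H_1)-\tr(\varphi^n|\mathcal H_2)\bigr).
\end{align*}
\end{prop}

The proof is given in Appendix \ref{app:B}.

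\begin{cor}\label{cor:sums}
Let the pairs $(k_j,h_j)\in\Z_{\ge1}\times G$ be distinct. Let $\rho$ be an algebraic representation of $\bG=\prod_j\Sp_{2k_j}$, and let $I$ be the dimension of its space of invariants. Then there are complex numbers $\mu_1,\ldots,\mu_M$ such that
\begin{align}
\sum_{y\in G_n}\tr\rho\Bigl(\bigl(\sigma F_{k_j,n}(y+h_j)\bigr)_j\Bigr)
=(\varepsilon^n-1)\Bigl(I-\sum_{l=1}^M\mu_l^n\Bigr)\qquad(n\ge1).
\label{eq:sums}
\end{align}
The integer $M$ depends only on $\bG$ and $\rho$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:lefschetz} to the cocycle extending $\rho(\bA)$. By Corollary \ref{cor:inv}, the space $\mathcal H_2$ consists of the constant invariant vectors, and $\varphi$ fixes them. The degree of $\rho(\bA(U))$ is bounded in terms of $\rho$. So is $\dim\mathcal H_1$, by Proposition \ref{prop:finite}. Now apply $\sigma$, which inverts $\varepsilon$ and commutes with the character of $\rho$.
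\end{proof}

The minus sign in \eqref{eq:sums}, which appears only after $\sigma$ is applied, is essential in both arguments below.

\subsection{The conjugacy classes}

\begin{prop}\label{prop:pure}
All eigenvalues of $\sigma F_{k,n}(y)$ have absolute value one.
\end{prop}

\begin{proof}
By Proposition \ref{prop:circle} for $\gamma^n$, the image under $\sigma$ of the right side of \eqref{eq:frob} is real. So $(\tr\sigma F_{k,n}(y))^m\ge0$ when $4k$ divides $m$. Apply \eqref{eq:sums} to the $m$-th tensor power of the standard representation. We see that $\sum_l\mu_l^n$ is real and at most $I$ for all $n$.

By Dirichlet's approximation theorem, there are arbitrarily large $n$ for which all $\mu_l^n$ lie in the sector $|\arg z|\le\pi/4$. Hence $|\mu_l|\le1$. Keeping one term of \eqref{eq:sums} at level $nj$, we get
\begin{align*}
\bigl|\tr\bigl((\sigma F_{k,n}(y))^j\bigr)\bigr|^m\le(I+M)\varepsilon^{nj}\qquad(j\ge1).
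\end{align*}
Thus the spectral radius of $\sigma F_{k,n}(y)$ is at most $\varepsilon^{n/m}$. Let $m\to\infty$, and recall that the determinant is one.
\end{proof}

The map $y\mapsto\chi_y=\sigma\circ B(\cdot,y)$ is an isomorphism from $G$ to its character group. By \eqref{eq:frob}, the number $\Kl_k(\chi_y)$ equals $\tr\sigma F_{k,1}(y)$ times a root of unity independent of $y$. Both functions of $y$ are real and not identically zero, so this root of unity is a sign.

\begin{definition}
We denote by $\theta_k(\chi_y)$ the conjugacy class of $\USp(2k)$ with the same eigenvalues as $\pm\sigma F_{k,1}(y)$, where $\pm$ is the above sign. Thus $\Kl_k(\chi)=\tr\theta_k(\chi)$.
\end{definition}

\subsection{Equidistribution}

\begin{thm}[Sato--Tate law]\label{thm:main}
Let $\rho$ be a non-trivial irreducible representation of $\prod_{j=1}^\nu\USp(2k_j)$, of dimension $\ell$. There is an integer $M$, depending only on the $k_j$ and on $\rho$, with the following property. For every $\gamma$, every $\sigma$, and all characters $\chi_1,\ldots,\chi_\nu$ of $G$ such that the pairs $(k_j,\chi_j)$ are distinct,
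\begin{align*}
\Bigl|\frac1N\sum_\chi\tr\rho\bigl(\theta_{k_1}(\chi\chi_1),\ldots,\theta_{k_\nu}(\chi\chi_\nu)\bigr)\Bigr|^2
\le2(\ell^2+M)\Bigl(\frac{\nu^2}N\Bigr)^{1/(M+1)}.
\end{align*}
Consequently these tuples become equidistributed for the Haar measure as $N\to\infty$.
\end{thm}

\begin{proof}
Write $\chi_j=\chi_{h_j}$ with $h_j\in G$, and extend $\rho$ to $\bG$. Let $t_n(y)$ be the summand in \eqref{eq:sums}. Every representation of $\bG$ is self-dual, so Proposition \ref{prop:pure} shows that $t_n$ is real and $|t_n|\le\ell$. The signs in the definition of $\theta_k$ are central. Hence the average to be estimated is, up to sign,
\begin{align*}
E=\frac1N\sum_{y\in G}t_1(y).
\end{align*}

For $h\in G$ and $n\ge1$, set
\begin{align*}
P_n(h)=\frac1{\varepsilon^n-1}\sum_{y\in G_n}t_n(y)t_n(y+h).
\end{align*}
This function is positive definite on $G$, because it is the restriction of an autocorrelation on $G_n$. Since $N_n=(\varepsilon^n-1)(1-\varepsilon^{-n})$, we have $|P_n|\le\ell^2$. The mean of $P_1$ over $G$ is $(1-\varepsilon^{-1})E^2\ge E^2/2$.

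Suppose that $h$ is not one of the differences $h_j-h_l$. Then the $2\nu$ pairs $(k_j,h_j)$ and $(k_j,h_j+h)$ are distinct. The representation $\rho\boxtimes\rho$ of $\bG\times\bG$ has no invariants. So Corollary \ref{cor:sums} gives $P_n(h)=-\sum_{l=1}^M\mu_l(h)^n$, where $M$ depends only on $\bG$ and $\rho$. Equivalently,
\begin{align}
\exp\Bigl(\sum_{n\ge1}P_n(h)\frac{T^n}n\Bigr)=\prod_{l=1}^M\bigl(1-\mu_l(h)T\bigr).
\label{eq:Lpoly}
\end{align}

For every $h\in G$, let $J(h)$ be the coefficient of $T^{M+1}$ on the left side of \eqref{eq:Lpoly}. We have just seen that $J$ vanishes outside a set of at most $\nu^2$ elements. Comparison with $(1-T)^{-\ell^2}$ gives
\begin{align*}
|J(h)|\le\binom{\ell^2+M}{M+1}\le\frac{(\ell^2+M)^{M+1}}{(M+1)!}.
\end{align*}

On the other hand, $J$ is the sum of $P_1^{M+1}/(M+1)!$ and of other products of the $P_n$ with positive coefficients. A product of positive definite functions is positive definite, and so has non-negative mean. Moreover, $P_1$ is the sum of its mean and a positive definite function. Hence the mean of $P_1^{M+1}$ is at least $(E^2/2)^{M+1}$. We conclude that
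\begin{align*}
\frac{(E^2/2)^{M+1}}{(M+1)!}\le\frac1N\sum_{h\in G}J(h)
\le\frac{\nu^2}N\cdot\frac{(\ell^2+M)^{M+1}}{(M+1)!}.
\end{align*}
This is the stated inequality. Equidistribution follows from the Peter--Weyl theorem.
\end{proof}

The trace of a Haar-distributed element of $\USp(2)=\mathrm{SU}(2)$ has density $\sqrt{4-t^2}/2\pi$. So the case $\nu=k_1=1$ is the semicircle law stated in the introduction.

\subsection{Partial sums}

The following corollary is the counterpart of the convergence in finite distributions of Kloosterman paths \cite{KS}. Partial sums correspond to indicator functions of intervals.

\begin{cor}
Let $\gamma=\left(\begin{smallmatrix}N+2&-1\\1&0\end{smallmatrix}\right)$, so that $G=\Z/N\Z$. Let $f$ be Riemann integrable on $\R/\Z$, and let $y$ be uniformly distributed in $\Z/N\Z$. As $N\to\infty$, the random variable
\begin{align*}
\Sigma_N(f)=\frac1{\sqrt N}\sum_{j=0}^{N-1}f(j/N)\,u(j)\,\e(jy/N)
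\end{align*}
converges in law to $\sum_{h\in\Z}\hat f(h)s_h$, where the $s_h$ are independent semicircular variables. The convergence holds jointly for finitely many $f$.
\end{cor}

\begin{proof}
For a trigonometric polynomial $f$, the sum $\Sigma_N(f)$ is a fixed linear combination of translates of $\Kl_1$, and Theorem \ref{thm:main} applies. In general, Parseval's identity and $|u|\le1$ bound the mean square of $\Sigma_N(f)$ by $N^{-1}\sum_j|f(j/N)|^2$, which tends to $\|f\|_2^2$. So we may approximate $f$ in $L^2$ by trigonometric polynomials.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:finite}}\label{app:A}

We begin with a small divisor estimate of the usual kind (compare \cite{DV}).

\begin{lem}\label{lem:small}
Let $x\in\K$, and suppose that $q^{-j}\ne\e(x)$ for $j\ge j_0\ge1$. Then there is $c_1>0$ such that $\prod_{j=j_0}^J|q^{-j}-\e(x)|\ge c_1^J$ for all $J\ge j_0$.
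\end{lem}

\begin{proof}
Some positive multiple of $x$ lies in $L$, and $\tau$ is badly approximable. So for some $c_2>0$, the points $j\tau+x$ $(j_0\le j\le J)$ of $\R/\Z$ are at distance at least $c_2/J$ from each other and from $0$. The $l$-th nearest to $0$ is at distance at least $c_2l/(2J)$ from it. Now use Stirling's formula.
\end{proof}

Let $\cO_0$ be the space of germs of holomorphic functions on punctured discs centred at $0$.

\begin{lem}\label{lem:local}
Let $A$ be admissible.
\begin{enumerate}
\item For every $g\in\cO_0^\ell$ there is $f\in\cO_0^\ell$ such that $g-\cD f$ is meromorphic.
\item If $f\in\cO_0^\ell$ and $\cD f=0$, then $f$ is meromorphic.
\end{enumerate}
\end{lem}

\begin{proof}
Both assertions are invariant under equivalence over $\C(U)$. By the cyclic vector lemma, we may replace $\cD$ by a scalar operator
\begin{align*}
\mathcal P=\sum_{l=0}^{l_0}U^lp_l(T),\qquad (Tf)(U)=f(qU),
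\end{align*}
where the $p_l$ are polynomials and $p_0\ne0$.

We claim that every non-zero root $\lambda$ of $p_0$ lies in $\e(\K)$. After multiplying $\lambda$ by a power of $q$, we may assume that $p_0(\lambda q^j)\ne0$ for $j\ge1$. Then $\sum_lU^lp_l(\lambda T)$ annihilates a non-zero formal power series. So $\lambda f(qU)=A(U)f(U)$ has a non-zero formal solution. This means that $\lambda$ is a composition factor of $A$ at $0$, and the claim follows from admissibility.

Write $f=\sum_jf_jU^{-j}$ and $g=\sum_jg_jU^{-j}$. Choose $j_0\ge1$ such that $p_0(q^{-j})\ne0$ for $j\ge j_0$. The coefficient of $U^{-j}$ in the equation $\mathcal Pf=g$ is
\begin{align}
p_0(q^{-j})f_j=g_j-\sum_{l=1}^{l_0}p_l(q^{-j-l})f_{j+l}.
\label{eq:down}
\end{align}
The coefficients $p_l(q^{-j})$ are bounded. By Lemma \ref{lem:small}, solving \eqref{eq:down} downwards from $J$ to $j_0$ enlarges the data by a factor of at most $C_1^J$, for a constant $C_1$.

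For (1), we solve \eqref{eq:down} for $j\ge j_0$ with the right side $U^{-J}$, taking $f_j=0$ for $j>J$. We multiply the result by $g_J$ and sum over $J\ge j_0$. This gives $|f_j|\le\sum_{J\ge j}C_1^J|g_J|$. Since $|g_J|^{1/J}\to0$, the series $f=\sum_{j\ge j_0}f_jU^{-j}$ converges on $\C^\times$, and $g-\mathcal Pf$ is meromorphic.

For (2), we have $|f_j|\le C_1^J\max_{1\le l\le l_0}|f_{J+l}|$ whenever $j_0\le j\le J$. Letting $J\to\infty$, we get $f_j=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Lemma \ref{lem:local} holds at $\infty$ as well. Hence $\ker\cD$ consists of Laurent polynomials. Its dimension is at most $\ell$, since a solution which vanishes at one point vanishes on an infinite orbit.

Let $g\in\cO(\C^\times)^\ell$. Take the germs given by Lemma \ref{lem:local} (1) at $0$ and at $\infty$, and let $f$ be the sum of their principal parts. Then $g-\cD f$ is a Laurent polynomial. So it suffices to bound the cokernel of $\cD$ on Laurent polynomials. Let $\mathcal L_J$ be the space of vectors involving only the powers $U^j$ with $|j|\le J$. That cokernel is the direct limit of the spaces $\mathcal L_{J+D}/\cD\mathcal L_J$, each of which has dimension at most $2D\ell+\ell$.
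\end{proof}

\section{Proof of Proposition \ref{prop:lefschetz}}\label{app:B}

The argument is a form of the Atiyah--Bott fixed point formula. Replacing $\gamma$ by $\gamma^n$, we may assume that $n=1$. Put $g_\lambda(z)=\varepsilon z+\lambda$.

The homology of $L$ with coefficients in any $\Gamma$-module $\mathcal V$ is computed by the Koszul complex $\mathcal V\to\mathcal V^2\to\mathcal V$. Lift multiplication by $\varepsilon$ to the Koszul resolution of $\Z$. This gives a chain map $\Theta=(\Theta_2,\Theta_1,\Theta_0)$ inducing $\varphi$ on homology. Its matrix entries are finite $\Z$-linear combinations of the $g_\lambda$, and they do not depend on $\mathcal V$. Write the alternating sum of its diagonal entries as $\sum_\lambda n_\lambda g_\lambda$.

\begin{lem}\label{lem:index}
The sum of the $n_\lambda$ over each coset of $(\varepsilon-1)L$ in $L$ is $-1$.
\end{lem}

\begin{proof}
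Take for $\mathcal V$ a character $\psi$ of $L/(\varepsilon-1)L$, with $\varphi$ acting trivially. Then $\sum_\lambda n_\lambda\psi(\lambda)$ is the Lefschetz number of $\varphi$. It is zero for $\psi\ne1$, because the homology vanishes. It is $\det(1-\gamma)=-N$ for $\psi=1$. Now apply Fourier inversion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lefschetz}]
In degree $j$, replace $\cO(\C)$ by the Bergman space of the disc $|z|<\varrho+j(1+|\tau|)$. We obtain a complex of Hilbert spaces with bounded differentials. Take $\varrho$ so large that, for every $\varrho'\ge\varrho$, the inverse of each $g_\lambda$ occurring in $\Theta$ maps the closed disc of radius $\varrho'+1$ into the open disc of radius $\varrho'$. Then $g_\lambda$ acts as a weighted composition operator of trace class. Its trace is $\tr F_1(y)/(1-\varepsilon^{-1})$, where $y=\lambda/(1-\varepsilon)$ is its fixed point (see \cite{Ru}). By Lemma \ref{lem:index},
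\begin{align}
\sum_j(-1)^j\operatorname{Tr}\Theta_j=-\frac1{1-\varepsilon^{-1}}\sum_{y\in G}\tr F_1(y).
\label{eq:AB}
\end{align}

Let $\mu\ne0$. If $(\Theta_j-\mu)f$ is entire, then so is $f$, because $\Theta_j$ enlarges the disc of holomorphy. Hence the generalized $\mu$-eigenspaces form a finite-dimensional complex of entire functions. The Riesz projections commute with the differentials. So this complex is a direct summand of the Koszul complex of $\cO(\C)^\ell$, and $\Theta-\mu$ is bijective on the complementary summand. Its homology is therefore the generalized $\mu$-eigenspace of $\varphi$ on the $\mathcal H_j$.

The spaces $\mathcal H_j$ are finite-dimensional by Proposition \ref{prop:finite}. Summing over $\mu$ by Lidskii's theorem, we find that the left side of \eqref{eq:AB} equals $\tr(\varphi|\mathcal H_2)-\tr(\varphi|\mathcal H_1)$.
\end{proof}

\end{document}
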